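\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Ff}{\mathfrak f}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fj}{\mathfrak j}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
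\newcommand{\RU}{\mathrm U}
\newcommand{\N}{\mathrm N}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bd}{\mathbf d}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title[Unitary Ginzburg--Rallis periods]{Unitary Ginzburg--Rallis periods and the central value of the exterior cube $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global period attached to the unitary Ginzburg--Rallis model. Let $\pi$ be a generic cuspidal representation of the quasi-split group $\GU_6$ over a number field. We prove that if the central exterior cube $L$-value of $\pi$ is nonzero, then the period is nonzero on a nearly equivalent cuspidal representation of an inner form. For tempered $\pi$ we also prove the converse, using the endoscopic classification. The proof compares a quaternionic Kuznetsov formula with a trace formula built from theta series on $\Sp_6$. Its main local ingredient is a fundamental lemma for the full spherical Hecke algebra of $\GU_6$.
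\end{abstract}
\maketitle

\section{Introduction and Main Results}
\subsection{Main results}
Let $E/F$ be a quadratic extension of number fields, with conjugation $x\mapsto\bar x$ and quadratic character $\eta$. Let $\BA$ be the adeles of $F$, let $\psi$ be a nontrivial character of $F\backslash\BA$, and put $\psi_E=\psi\circ\tr_{E/F}$. Let $D$ be a quaternion algebra over $F$, possibly split, with main involution $\iota$, reduced norm $\N$ and reduced trace $\tr$. On $D_E=D\otimes E$ put $x^*=\bar x^\iota$. With $w_3$ the antidiagonal permutation matrix, define
$$G_D=\{g\in\GL_3(D_E)\colon {}^tg^*w_3g=\lambda(g)w_3,\ \lambda(g)\in F^\times\}.$$
For $D=M_2(F)$ this is the quasi-split group $G=\GU_6$, and every $G_D$ is an inner form of $G$. Let $P_D=M_DU_D$ be the upper triangular parabolic subgroup. The character $\xi(u)=\psi_E(\tr u_{12})$ of $U_D(\BA)$ is fixed by the diagonal copy of $D^\times$. For a cusp form $\varphi$ on $\BA^\times G_D(F)\backslash G_D(\BA)$, the \emph{unitary Ginzburg--Rallis period} is
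$$\CP_D(\varphi)=\int_{\BA^\times D^\times\backslash D^\times(\BA)}\int_{U_D(F)\backslash U_D(\BA)}\varphi(uh)\xi(u)^{-1}\,du\,dh .$$

At a place that does not split in $E$, the corresponding local model is the one introduced by Wan and Zhang \cite{WZ}. They computed its multiplicities, and they predicted in \cite[Remark 1.5]{WZ} that $\CP_D$ is related to the central value of the exterior cube $L$-function. The conjecture that the period and the central value vanish together is stated in the introduction of \cite{Z}. We use the partial $L$-function $L^S(s,\pi,\wedge^3)$ of \cite{Z}, where $S$ is a finite set of places outside which all data are unramified. Two representations are \emph{nearly equivalent} if almost all their local components are isomorphic.

\begin{thm}\label{main}
Let $\pi$ be a globally generic cuspidal automorphic representation of $G(\BA)$ whose central character is trivial on $\BA^\times$.
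\begin{enumerate}
\item If $L^S(\frac12,\pi,\wedge^3)\ne0$, then there are a quaternion algebra $D$ and a cuspidal representation $\pi_D$ of $G_D(\BA)$, nearly equivalent to $\pi$, on which $\CP_D$ is nonzero.
\item If $\pi$ is tempered at every place, the converse holds.
\end{enumerate}
\end{thm}

There is no restriction on $E/F$, on the ramification or on the archimedean components, and $\pi$ may be endoscopic. The theorem follows from a statement about a single $D$, in which temperedness plays no role. Let $Z(s,\varphi,\Ff)$ be the zeta integral that represents the $L$-function, and let $\Pi(D)$ be the space of Siegel--Weil sections attached to $D$ (see Section \ref{sec:zeta}).

\begin{thm}\label{main2}
Let $\pi$ be as in Theorem \ref{main} and fix $D$. The following are equivalent.
\begin{enumerate}
\item $\CP_D$ is nonzero on a cuspidal representation nearly equivalent to $\pi$.
\item $Z(0,\varphi,\Ff)\ne0$ for some $\Ff\in\Pi(D)$ and some $\varphi$ in a generic cuspidal representation of $G(\BA)$ nearly equivalent to $\pi$.
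\end{enumerate}
\end{thm}

\begin{rmk}
The implications that start from a nonzero period use one finiteness statement, Proposition \ref{near}(3), which comes from the endoscopic classification \cite{Mok,KMSW} and has the same status as that classification. Theorem \ref{main}(1) does not use it. We do not prove an Ichino--Ikeda type formula, and we do not discuss the uniqueness of $D$.
\end{rmk}

\begin{rmk}
The period twisted by a character $\chi\circ\N$ of $D^\times(\BA)$ reduces to $\CP_D$ on replacing $\pi$ by a twist by a character of the similitude factor.
\end{rmk}

\begin{rmk}
The original conjecture, for $\GL_6$, is due to Ginzburg and Rallis \cite[\S4]{GR}. In that case Pollack, Wan and Zydor \cite{PWZ} showed, for split $D$ and under a condition on $L(\frac32)$, that a nonzero period forces a nonzero central value. It is remarked in \cite{Z} that their method should extend to $\GU_6$ under certain conditions. Local multiplicity one for the unitary model is proved in \cite{GMZ}; it is not needed here.
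\end{rmk}

\subsection{Remarks on the proofs}
The zeta integral pairs $\varphi$ with a Siegel Eisenstein series on $\GSp_6\subset G$. By the Siegel--Weil formula, its central value is the integral of a theta lift of $\varphi|_{\GSp_6}$ over $D^\times\times D^\times$. This step is due to Harris and Kudla \cite{HK} for the triple product and to Ginzburg and Rallis \cite{GR} for $\GL_6$. For the triple product, Shimizu's theorem identifies the theta lift. Our task is to identify it for $\GU_6$. Theorem \ref{spectral} shows that it is a $(\xi,\xi)$-Fourier coefficient of an automorphic kernel on $G_D$.

The proof is a comparison of trace formulas, and the main point is the fundamental lemma. We apply to each side the Hecke operator whose eigenvalue is the standard $L$-function, and take a partial Fourier transform. Both results satisfy the functional equation of the doubling method for $\RU_2$. An uncertainty principle then reduces the lemma to a few initial values. The use of uncertainty principles in fundamental lemmas goes back to Jacquet \cite{J} and Beuzart-Plessis \cite{B}; see \cite{MaW} for a recent case. One of our two functional equations is a variant of Ikeda's analysis of Fourier--Jacobi coefficients \cite{Ik}.

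We do not prove smooth transfer in general. At the bad places we use only test functions of regular support, and show that they detect every relative character we need. The method for this follows \cite{JSZ,AG,AGK}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains notation and known results. In Section \ref{sec:tf} we state the fundamental lemma, the spectral identity and a nonvanishing proposition. Section \ref{sec:main} deduces the main theorems from them. They are proved in Section \ref{sec:fl}, Section \ref{sec:spec} and Appendix \ref{sec:app} respectively.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and conventions}
We write $P=MU$ for $P_D$ when $D=M_2(F)$, and $\bar U_D$ for the lower triangular unipotent subgroup, with character $\bar\xi(\bar u)=\psi_E(\tr\bar u_{21})$. The element $w'\in G_D(F)$ with antidiagonal entries $1,-1,1$ commutes with $D^\times$ and conjugates $(\bar U_D,\bar\xi)$ to $(U_D,\xi)$. Put $[G_D]=\BA^\times G_D(F)\backslash G_D(\BA)$. Unipotent adelic quotients have volume one. Right translation is denoted by $R$, and $\pair{a,b}=\tr(a^\iota b)$ on $D_E$.

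A finite place is \emph{good} if $E$ and $\psi$ are unramified there, $D$ is split, and the residue field has odd order $q\ge7$. At a good place $K=G(\CO)$, the spherical Hecke algebra is $\CH$, and groups of integral points have volume one.

\subsection{The symplectic subgroup}
Let $\mathsf S$ be the symplectic form on $V=E^6$ with $\mathsf S(e_1,e_2)=\mathsf S(e_3,e_4)=\mathsf S(e_5,e_6)=1$ and the other pairs orthogonal. Give $V$ the $F$-structure for which $\bar e_1=e_5$, $\bar e_2=e_6$, and $e_3,e_4$ are rational. Then $G$ is the similitude group of $\mathsf S(\bar v,v')$. It contains the $F$-groups $\Sp\subset\GSp$ of $\mathsf S$, and the elements $\bd(\nu)=\diag(\nu,1,\nu,1,\nu,1)$. By Witt's theorem,
$$G^{reg}:=\{g\colon \mathsf S(ge_1,ge_2)\in E^\times\}=\Sp\cdot P,\qquad \Sp\cap P=\SL_2(E)\times\SL_2(F).$$
Let $N_0\subset G$ be the upper triangular unipotent group, with generic character $\psi_0(n)=\psi_E(n_{12}+n_{23})\psi(n_{34})$.

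Let $\omega$ be the Weil representation of $\Sp$ attached to $(D,\N)$. We use the Schr\"odinger model for the Lagrangian spanned by $e_1,e_3,e_5$, which consists of Schwartz functions $\phi(p,d)$ on $D_E\oplus D$. Let $h(\alpha,\beta,c)\in\Sp$ fix this Lagrangian and send
$$e_2\mapsto e_2+\alpha e_1+\beta e_3,\qquad e_4\mapsto e_4+\beta e_1+ce_3+\bar\beta e_5 .$$
It acts by multiplication by $\psi_E(\alpha\N p+\beta\pair{p,d})\psi(c\N d)$. For split $D$, the element $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in\SL_2(E)$ acts by the Fourier transform in $p$ with kernel $\psi_E(\pair{p,z})$.

For $h=(h_1,h_2)\in D^\times\times D^\times$ put $\nu=\N h_2/\N h_1$ and
$$L(h)\phi(p,d)=|\nu|^{-3}\phi(h_2^{-1}ph_1,h_2^{-1}dh_1).$$
Let $\theta(g,\phi)$ be the theta series. The theta lift of a cusp form $\varphi$ on $[G]$ is
$$\theta(\varphi,\phi)(h)=\int_{\Sp(F)\backslash\Sp(\BA)}\theta(g,L(h)\phi)\,\varphi(g\bd(\nu)^{-1})\,dg .$$

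\subsection{The zeta integral}\label{sec:zeta}
Let $E(g,s,\Ff)$ be the Siegel Eisenstein series on $\GSp$ induced from $|\det|^s$, and let $Z(s,\varphi,\Ff)$ be the integral of $\varphi E$ over $\BA^\times\GSp(F)\backslash\GSp(\BA)$. By \cite[\S\S2--4]{Z}, which extends \cite{GR}, the integral unfolds to the Whittaker function of $\varphi$, and
\begin{equation}\label{euler}
Z(s,\varphi,\Ff)=\frac{L^S(\frac{s+1}2,\pi,\wedge^3)}{\zeta^S(s+2)\zeta^S(2s+2)}\prod_{v\in S}Z_v(s).
\end{equation}
The local integrals are meromorphic, and the data can be chosen so that they do not vanish at a given point.

If $\pi_v$ is tempered, then $Z_v(s)$ converges for $\mathrm{Re}\,s>-1$. Indeed, the Iwasawa decomposition and the usual bound on tempered Whittaker functions majorize it, up to logarithms, by
$$\int|t_1t_2/t_3|^{\mathrm{Re}\,s+1}\max(1,|x|)^{-\mathrm{Re}\,s-2}\,d^\times t\,dx ,$$
with rapid decay outside $|t_1|\le|t_2|\le|t_3|\le1$.

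We recall the Siegel--Weil formula \cite[Theorem 4.2]{HK}. At $s=0$ the induced representation is the sum of spaces $\Pi(D)$ and of incoherent summands, and the Eisenstein series vanishes on the latter. The space $\Pi(D)$ is spanned by the $\GSp(F)$-translates of the sections $\Ff_\phi(g)=\omega(g)\phi(0)$. Moreover
\begin{equation}\label{SW}
Z(0,\varphi,\Ff_\phi)=c_D\,\CZ_D(\varphi,\phi),\qquad \CZ_D(\varphi,\phi)=\int_{(\BA^\times D^\times\backslash D^\times(\BA))^2}\theta(\varphi,\phi)(h)\,dh,
\end{equation}
with $c_D\ne0$. Here we may integrate over the identity component of the orthogonal group, because the determinant character of a local $\mathrm O_4$ has no theta lift to $\Sp_6$. For split $D$, one first applies to $\phi$ a Hecke operator of the orthogonal group, acting by $1$ on constants, which makes the theta kernel rapidly decreasing in $h$ \cite{Ic}. This does not change the integral when $\theta(\varphi,\phi)$ is integrable. The form $\CZ_D$ is continuous, so its nonvanishing can be tested on smooth or on $K_\infty$-finite vectors.

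\subsection{Near equivalence classes}
Let $\pi$ be as in Theorem \ref{main}. Suppose that the places outside $S$ are good and that $\pi$ is unramified there. Let $c$ be its eigencharacter on $\CH^S=\otimes_{v\notin S}\CH_v$, and let $L^2_c([G_D])$ be the $c$-eigenspace in the $K^S$-fixed vectors.

\begin{prop}\label{near}
\begin{enumerate}
\item $L^2_c([G_D])$ is cuspidal.
\item Every generic constituent of $L^2_c([G])$ has local components $\pi_v$ or $\pi_v\otimes\eta_v\circ\lambda$.
\item $L^2_c([G_D])$ has finite length.
\end{enumerate}
\end{prop}
\begin{proof}
The base change of $\pi$ is an isobaric sum of distinct conjugate self-dual cuspidal representations \cite{KK,GRS}. Suppose that $c$ came from a cuspidal representation $\tau\otimes\sigma$ of a proper Levi subgroup. The unitary factor $\sigma$ is generic at almost all split places. It therefore has a weak base change, by \cite[\S1.2]{BLZZ} or, in rank two, by the theory of $\GL_2$. By \cite[Theorem A]{R}, the base change of $\pi$ would then contain a cuspidal representation and its conjugate dual as two separate summands. This is impossible, which proves (1).

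Part (2) follows by restriction to $\RU_6$ from Morimoto's rigidity theorem \cite{Mor}, which says that nearly equivalent $\psi_0$-generic cuspidal representations of $\RU_6$ are isomorphic.

For (3) we restrict to the unitary group in $G_D$. By the proof of (1), no proper Levi subgroup contributes to the $c$-part of the discrete trace formula. By the stabilization and the stable multiplicity formula (\cite{Mok}, \cite[\S3.3]{KMSW}), this part is a finite sum of transfers of stable characters. Each of these is a virtual character of finite length \cite{A}.
\end{proof}

\section{The trace formula}\label{sec:tf}
\subsection{Orbital integrals}
In this subsection $F$ is local. Let $\Omega$ be the span of the functions
$$\Phi_{f,\phi}(g)=\int_{\Sp}f(g'g)\,\omega(g')^{-1}\phi\,dg',\qquad f\in C_c^\infty(G),\ \phi\in\CS(D_E\oplus D).$$
They satisfy $\Phi(g'g)=\omega(g')\Phi(g)$ for $g'\in\Sp$.

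An element $x=\diag(x_1,x_2,\lambda x_1^{*-1})$ of $M_D$ can be written with
$$x_1^{-1}=p,\qquad x_2^{-1}=y=d/\bar e,\qquad d\in D^\times,\ e\in E^\times ,$$
by Hilbert's theorem 90. Let $m(x)\in M$ have similitude $\lambda$ and first two blocks $\diag(\N p^{-1},1)$ and $\bar e\diag(\N d^{-1},1)$. For $\Phi\in\Omega$ and a test function $f'$ on $G_D$, define
\begin{align*}
I_x(\Phi)&=|\N p|_E|\N d|_F\int_U\Phi(m(x)u)(p,d)\,\psi_0(u)^{-1}du,\\
J_x(f')&=\int_{\bar U_D\times U_D}f'(\bar uxu)\,\bar\xi(\bar u)^{-1}\xi(u)^{-1}d\bar u\,du .
\end{align*}
The first integral does not depend on the choice of $(d,e)$, and $g\mapsto I_x(R(g)\Phi)$ is a Whittaker function. We say that $\Phi$ and $f'$ \emph{match} if $I_x(\Phi)=J_x(f')$ for all $x$.

For $h\in D^\times\times D^\times$ put
$$(h\Phi)(g)=L(h)\Phi(\bd(\nu)g),\qquad (hf')(g)=f'(h_1^{-1}gh_2).$$
On both sides this replaces $x$ by $h_1^{-1}xh_2$. Translation by $z\in E^\times$ replaces $x$ by $zx$ on both sides. So both operations preserve matching.

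We call $\Phi$ \emph{regular} if it is supported in $G^{reg}$, and $f'$ \emph{regular} if it is supported in $\bar U_DM_DU_D$. At archimedean places we allow $f'$ to be a Schwartz function on this open cell. Both open sets are products with the unipotent groups. Hence every regular $\Phi$ matches a regular $f'$. Conversely, the regular $\Phi$ give all the functions $\alpha(m(x))\phi(p,d)$, with $\alpha$ and $\phi$ of small support in local coordinates, and these span a dense subspace of $C_c^\infty(M_D)$.

\subsection{The statements}
At a good place let $\phi_0$ be the characteristic function of the integral points, and put $\Phi_0=\Phi_{1_K,\phi_0}$.

\begin{thm}[Fundamental lemma]\label{FL}
At a good place, $R(a)\Phi_0$ matches $R(a)1_K$ for every $a\in\CH$.
\end{thm}

We return to the global setting. Let $W(\varphi)$ be the $\psi_0$-Whittaker coefficient of $\varphi$. With sums over orthonormal bases of $L^2_c([G])$ and $L^2_c([G_D])$, put
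$$\varphi_f=\sum_\varphi W(\varphi)R(f)\bar\varphi,\qquad K_{f',c}(g,g')=\sum_{\varphi'}(R(f')\bar\varphi')(g)\,\varphi'(g').$$
Both are rapidly decreasing, by Proposition \ref{near}(1).

\begin{thm}[Spectral identity]\label{spectral}
Let $f,\phi,f'$ be factorizable and equal to $1_K,\phi_0,1_K$ outside $S$. Suppose that for $v\in S$ the functions $\Phi_{f_v,\phi_v}$ and $f'_v$ are regular and match. Then
$$\theta(\varphi_f,\phi)(h_1,h_2)=\iint K_{f',c}(\bar uh_1,uh_2)\,\bar\xi(\bar u)\xi(u)^{-1}d\bar u\,du,$$
where the integral is over the adelic quotients of $\bar U_D$ and $U_D$.
\end{thm}

A distribution on a reductive group over a local field is \emph{admissible} if it is a finite sum of generalized matrix coefficients of irreducible admissible representations.

\begin{prop}\label{nonzero}
Let $T$ be a nonzero admissible distribution, over any local field of characteristic zero.
\begin{enumerate}
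\item If $T$ lives on $G$ and is right equivariant for a generic character of $N_0$, then it is nonzero on $G^{reg}$.
\item If $T$ lives on $G_D$, is bi-invariant under $D^\times$, and is left $(\bar U_D,\bar\xi^{-1})$- and right $(U_D,\xi^{-1})$-equivariant, then it is nonzero on $\bar U_DM_DU_D$.
\end{enumerate}
\end{prop}

\section{The proof of the main theorems}\label{sec:main}
Integrate Theorem \ref{spectral} over $h_1$ and $h_2$. This gives
\begin{equation}\label{key}
\CZ_D(\varphi_f,\phi)=\sum_{\varphi'}\overline{\CP_D(R(w')R(\bar f')\varphi')}\;\CP_D(\varphi')
\end{equation}
for regular matching data.

\subsection{Proof of Theorem \ref{main2}}
Condition (2) is unchanged by complex conjugation of $\varphi$ and $\Ff$. Assume it. By \eqref{SW}, for $S$ large and some factorizable $\phi$, the form $\CZ_D(\cdot,\phi)$ is nonzero on the conjugate of $L^2_c([G])$. This form vanishes on cusp forms whose Whittaker function is zero. The orthogonal complement of these forms in $L^2_c([G])$ is multiplicity free, and it has finite length by Proposition \ref{near}(2). Hence $f_S\mapsto\CZ_D(\varphi_f,\phi)$ is a nonzero admissible distribution with Whittaker equivariance.

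Apply Proposition \ref{nonzero}(1) to one place of $S$ at a time. We get a factorizable $f_S$ of regular support on which this distribution is nonzero. Choose a matching regular $f'_S$. By \eqref{key}, $\CP_D$ is nonzero on $L^2_c([G_D])$, hence on one of its irreducible constituents. That constituent is cuspidal, so (1) holds.

Conversely, assume (1), and take $S$ so large that $\CP_D$ is nonzero on $L^2_c([G_D])$. The right side of \eqref{key} is a distribution in $f'_S$. It is nonzero because it is a translate of a nontrivial sum of distributions of positive type, and it is admissible by Proposition \ref{near}(3). By Proposition \ref{nonzero}(2) it is nonzero on a regular $f'_S$. On regular functions it depends continuously on $x\mapsto J_x(f'_S)$, so we may assume that $f'_S$ matches a regular $\Phi_{f_S,\phi_S}$. Then $\CZ_D(\varphi_f,\phi)\ne0$, and (2) follows from \eqref{SW}. \qed

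\subsection{Proof of Theorem \ref{main}}
If $L^S(\frac12,\pi,\wedge^3)\neq0$, then $Z(0,\cdot,\cdot)$ is nonzero on $\pi$ by \eqref{euler}. It is then nonzero on $\Pi(D)$ for some $D$, and Theorem \ref{main2} gives (1).

Now let $\pi$ be tempered, and suppose that the period is nonzero. By Theorem \ref{main2}, the zeta integral is nonzero at $s=0$ on a nearly equivalent generic representation. That representation is tempered by Proposition \ref{near}(2), so its local integrals are holomorphic at $s=0$. By \eqref{euler}, $L^{S'}(\frac12,\pi,\wedge^3)\ne0$ for $S'$ large. The unramified factors of $\pi$ are finite and nonzero at $\frac12$, so the same holds for $S$. \qed

\section{The proof of the fundamental lemma}\label{sec:fl}
We work at a good place, so that $G_D=G$ and $E$ is an unramified field or $F\times F$. Write $|\cdot|=|\cdot|_E$, $v_E=v\circ N_{E/F}$ and $t=q^{-s}$. Let $G_1=\ker\lambda$, with maximal compact subgroup $K_1$ and spherical Hecke algebra $\CH_1$.

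\subsection{Degenerate principal series}
Let $m$ be even, and consider a split skew-Hermitian space of dimension $2m$. Let $I_m(s)$ be the space of smooth functions on its Lagrangians with a volume element which are homogeneous of degree $-s-m/2$. Put
$$\ell^{(m)}_s=b_m(s)\|\cdot\|^{-s-m/2},\qquad b_m(s)=\prod_{i=1}^mL(2s+i,\eta^{m-i}).$$
Normalize the intertwining operator $M(s)\colon I_m(s)\to I_m(-s)$ so that it sends $\ell^{(m)}_s$ to $\ell^{(m)}_{-s}$. For a nondegenerate Hermitian matrix $B$, let $W_B$ be the $B$-th Fourier coefficient along the Siegel unipotent radical. It is entire in $s$, and \cite{Ka,KS}
\begin{equation}\label{karel}
W_B\circ M(s)=\eta(\det B)\,|\det B|_F^{-2s}\,W_B .
\end{equation}

Let $\CE$ be the space of families $\mu_s\in I_2(s)$ which are rational in $t$, are holomorphic for $\mathrm{Re}\,s\geq0$, and satisfy $M(s)\mu_s=\mu_{-s}$. For $y\in\RU_2=\{y\in D_E\colon yy^*=1\}$, let $\mu_s(y)$ be the value of $\mu_s$ on the graph of $y$.

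\begin{lem}\label{order}
Let $\mu\in\CE$, and suppose that $\mu_s(y)=\sum_{k\ge j}\mu_k(y)t^k$ for all $y$. If $j>0$, then $\mu=0$. If $j=0$, then $\mu_0(-y)=\mu_0(y)$.
\end{lem}
\begin{proof}
On $|t|=1$ the functions $\mu_s$ lie in the Harish-Chandra Schwartz space of $\RU_2$, and so do the $\mu_k$. Let $\sigma$ be irreducible and tempered, and put $Y(t)=\sigma(\mu_s)/L(s+\frac12,\sigma)$. The Laurent series of $Y$ on $|t|=1$ starts with $\sigma(\mu_j)t^j$. The functional equation of the doubling method \cite{LR} reads
$$Y(t^{-1})=\epsilon\, t^{a}\,Y(t),\qquad \epsilon\ne0,$$
where $a\ge0$ is the conductor exponent of the base change of $\sigma$. So $\sigma(\mu_j)\neq0$ forces $2j+a\le0$. Finally, $a>0$ if $\sigma(-1)=-1$.
\end{proof}

Pl\"ucker coordinates identify $I_2(s)$ with the functions on the cone $\N d=e\bar e$ in $D\oplus E$ which are homogeneous of degree $-2s-2$ under $F^\times$. The graph of $y=d/\bar e$ corresponds to $\bar e^{-1}(d,e)$.

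\begin{lem}\label{cone}
Let $\Psi\in\CS(D\oplus E)$ be fixed by $\SL_2(\CO)$ in the Weil representation of the form $\zeta\bar\zeta(\N d-e\bar e)$, where $\zeta\in E^\times$. Then the following family lies in $\CE$:
$$L(2s+1,\eta)\,|\zeta|^s|e|^{s+1}\int_{F^\times}\Psi(ad,ae)|a|_F^{2s+2}d^\times a .$$
\end{lem}
\begin{proof}
By Howe's theorem \cite[Ch.~5]{MVW}, $\Psi$ is a combination of characteristic functions of self-dual lattices. For $\zeta=1$ and the standard lattice the family is $\ell^{(2)}_s$. Any other lattice is obtained by a similitude of multiplier $\zeta\bar\zeta$, and gives a constant multiple of a translate of $\ell_s^{(2)}$.
\end{proof}

\subsection{A generating series}
Define elements $\ell_\Fa\in\CH_1$, indexed by the nonzero ideals of $\CO_E$, by requiring that $\ell_s=\sum\ell_\Fa|\Fa|^s$ have Satake transform equal to the Euler factor $L(s+\frac12)$ of the base change. They generate $\CH_1$, and $\ell_\Fa$ is supported where $(\det g)=\Fa/\bar\Fa$.

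We use two descriptions of $\ell_s$. By the Casselman--Shalika formula, a spherical Whittaker function $W$ satisfies
\begin{equation}\label{CS}
(R(\ell_s)W)(1)=L(2s+1,\eta)\int_{E^\times}W(\diag(a,1,1,1,1,\bar a^{-1}))|a|^{s-2}d^\times a .
\end{equation}
By the unramified computation of the doubling method \cite{LR}, $\ell_s(g)$ is the value of $\ell^{(6)}_s$ on the graph of $g$.

Let $\Phi$ and $f$ be right $K_1$-invariant data on $G_1$. For $x\in M\cap G_1$ with coordinates $(p,y)$, let $\CA_s(p,y)$ be either of
$$|\N p|^{-s-3}I_x(R(\ell_s)\Phi),\qquad |\N p|^{-s-3}J_x(R(\ell_s)f).$$

\begin{prop}\label{FE}
In both cases $\CA_s=\sum_{j\ge j_0}\CA_jt^j$, and each $\CA_j(\cdot,y)$ extends to a Schwartz function on $D_E$. For $z\in D_E^\times$, the Fourier transform in $p$ has the form
$$\hat\CA_s(z,y)=\psi_E(\tr z^{-1}\bar y)\,|\N z|^s\mu_s(y),$$
where $\mu\in\CE$ depends on $z$.
\end{prop}

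\begin{proof}[Proof for $\Phi$]
For $b\in\GL_3(E)$, let $[b]\in G_1$ act by $b$ on $\pair{e_1,e_2,e_3}$ and preserve $\pair{e_4,e_5,e_6}$. The unipotent radical of the stabilizer of $\pair{e_1,e_2,e_3}$ is the product of a subgroup $N'\subset U$ and the group of the $h(0,0,c)$. Fix $(d,e)$ with $\N d=e\bar e$. For $(b^{-1})_{33}=e$ put
$$\CB(b,p)=\int_{N'}\Phi(n[b])(p,d)\,\psi_0([b]^{-1}n[b])^{-1}dn .$$
The integrand is invariant under the $h(0,0,c)$. This gives three properties.
\begin{enumerate}
\item[(a)] $\CB(gb,\cdot)=\omega(g)\CB(b,\cdot)$ for $g\in\SL_2(E)$.
\item[(b)] $\CB(bk,p)=\CB(b,p)$ if $k\in\GL_3(\CO_E)$ has last row $(0,0,1)$.
\item[(c)] If $(b^{-1})_{31}=0$, and $\underline h$ is the restriction of $h(\alpha,\beta,0)$ to $\pair{e_1,e_2,e_3}$, then $\CB(\underline hb,p)=\psi_E(\alpha\N p+\beta\pair{p,d})\CB(b,p)$.
\end{enumerate}
For (c), write $h(\alpha,\beta,0)=n_0[\underline h]$ with $n_0\in N'$. The hypothesis gives $\psi_0([b]^{-1}n_0[b])=1$.

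We have $m(x)=[\diag(\N p^{-1},1,e^{-1})]$. Apply \eqref{CS}, move $u$ to the left, and put $A=a/\N p$. This gives
\begin{equation}\label{A1}
\CA_s(p,y)=L(2s+1,\eta)|e|\int_{E^\times}\int_{E^2}\CB(b,p)\,\psi_E(-r_2/e)\,|A|^{s-2}dr\,d^\times A,
\end{equation}
where $b$ has columns $Ae_1$, $e_2$ and $(r_1e_1+r_2e_2+e_3)/e$. The Gram matrix of $\mathsf S$ is bounded on the support of $\Phi$. So $A$ is bounded, and for fixed $|A|$ all the integrations are over compact sets. This proves the first assertion.

By (a), the Fourier transform replaces $b$ by $wb$. Put $r_1=-eB$, $r_2=-eB\alpha$ and $\beta=-1/(eB)$. Then $b'=\underline hwb$ has columns $-A(\alpha e_1+e_2+\beta e_3)$, $e_1$ and $Be_2$. By (c),
$$\int\CB(wb,z)\psi_E(-r_2/e)\,dr_2=|eB|\,\psi_E\Big(\frac{\pair{z,d}}{eB}\Big)\int\CB(b',z)\,\psi_E(\alpha(B-\N z))\,d\alpha .$$
Now use (b) twice. Adding multiples of the first column to the third shows that the left side depends only on $B$ modulo $A\CO_E$. Adding multiples of the second column to the first shows that $\CB(b',z)$ depends only on $\alpha$ modulo $A^{-1}\CO_E$. So the right side vanishes unless $B\equiv\N z$ modulo $A\CO_E$. The integral over $r_1$ is therefore $|eA|$ times the value at $B=\N z$. There the exponential factor equals $\psi_E(\tr z^{-1}\bar y)$.

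Put $\zeta=A/(eB)$, and let $x_{ij}$ denote elementary matrices. Moving the first column of $b'$ to the end gives $\diag(1,B,\zeta)x_{23}(-\zeta e)x_{13}(-A\alpha)$. Let $U^\flat=\{u\in U\colon u_{23}=0\}$ and $\psi^\flat(u)=\psi(-u_{25})$. For arbitrary $(d,e)\in D\oplus E$ set
$$\Psi_\zeta(d,e)=\int_{U^\flat}\Phi\big([\diag(1,B,\zeta)x_{23}(-\zeta e)]u\big)(z,d)\,\psi^\flat(u)^{-1}du .$$
By $K_1$-invariance, $\int\CB(b',z)\,d\alpha=|A|^{-1}|B|^3|\zeta|^2\Psi_\zeta(d,e)$. Hence
\begin{equation}\label{A2}
\hat\CA_s(z,y)=\psi_E(\tr z^{-1}\bar y)|\N z|^{s+2}L(2s+1,\eta)|e|^{s+1}\int_{E^\times}|\zeta|^s\Psi_\zeta(d,e)\,d^\times\zeta .
\end{equation}

The representation of $U$ induced from $\psi^\flat$ is the Schr\"odinger representation of a Heisenberg quotient of $U$ on $\CS(E)$. It extends to $\SL_2(F)\ltimes U$ by the Weil representation of the norm form of $E$. Up to the substitution $e\mapsto\zeta e$, the function $\Psi_\zeta$ is the compactly supported integral
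$$\int_U\Phi([\diag(1,B,\zeta)]u)(z,\cdot)\otimes\overline{u\cdot1_{\CO_E}}\,du .$$
The group $\SL_2(\CO)$ normalizes $U$ and fixes both $\Phi$ and $1_{\CO_E}$. So $\Psi_\zeta$ satisfies the hypothesis of Lemma \ref{cone}. For $a\in F^\times$ we have $\Psi_{a\zeta}(d,e)=|a|_F^2\Psi_\zeta(ad,ae)$. The determinant is bounded on the support of $\Phi$, so only finitely many classes of $\zeta$ modulo $F^\times\CO_E^\times$ contribute to \eqref{A2}. Lemma \ref{cone} finishes the proof.
\end{proof}

\begin{proof}[Proof for $f$]
We may assume that $f$ is the characteristic function of a coset of $K_1$. Then $R(\ell_s)f(g)$ is the value of a translate $\ell$ of $\ell^{(6)}_s$ on the graph $\{(v,gv)\}\subset V\oplus V'$, where $V'$ is $V$ with the opposite form. Write vectors as $(v_1,v_2,v_3;v_1',v_2',v_3')$ with $v_i\in V_i=E^2$. Let
$$\CL_y=\{v_1=v_3'=0,\ v_2=yv_2'\},$$
with the volume element given by the coordinates $v_3,v_1',v_2'$. Let $n(p)$ be the isometry which adds $pv_1'$ to $v_1$ and $p^*v_3$ to $v_3'$. The graph of $x$ is $n(p)\CL_y$, and the two volume elements differ by a factor of absolute value $|\N p|$. Therefore
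\begin{equation}\label{A3}
\CA_s(p,y)=\int_{U\times\bar U}\ell(u\bar u\,n(p)\CL_y)\,\xi(u)\bar\xi(\bar u)^{-1}du\,d\bar u,
\end{equation}
where $U$ acts on $V$ and $\bar U$ on $V'$. The height of $u\bar un(p)\CL_y$ is bounded below, and it is a proper function of $(u,\bar u,p)$. This proves the first assertion. The integrals below converge for $\mathrm{Re}\,s$ large, being dominated by intertwining integrals.

Let $\CN$ be the unipotent radical of the stabilizer of $V_1\oplus V_3'$. Let $\CN_1\subset\CN$ be the preimage of the subgroup $\Hom(V_2\oplus V_2',V_1)$ of its abelianization. It is the product of the $n(p)$, the center of $\bar U$, and the unipotent radical of the stabilizer of $V_1$ in $V\oplus V_2'$. Let $\chi_z$ be its character which is $\psi_E(\pair{p,z})$ on $n(p)$ and trivial on the other two factors. For a Lagrangian $\CL\subset V_2\oplus V_2'$ put
$$\rho(\ell)(\CL)=\int_{\CN_1/\mathrm{Stab}}\ell\big(n(V_3\oplus V_1'\oplus\CL)\big)\chi_z(n)\,dn .$$
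This defines an intertwining map $I_6(s)\to I_2(s)$. The integral over the center of $\CN$ is one of the $W_B$, with $m=4$. The remaining integral has compact support, because $\ell$ is smooth and $z$ is invertible. So $\rho$ is entire. By Fourier inversion,
$$W_T(\rho(\ell))=\int_{D_E}W_{B(C)}(\ell)\,dC,\qquad B(C)=\begin{pmatrix}0&z&0\\ z^*&0&C\\0&C^*&T\end{pmatrix},$$
in suitable bases, and again the support is compact. We have $\det B(C)=N_{E/F}(\N z)\det T$ for every $C$. Apply \eqref{karel} with $m=6$ and with $m=2$, to $\ell$ and all its translates. Since $I_2(s)$ is irreducible for generic $s$, we get
\begin{equation}\label{rho}
|\N z|^{-s}\rho(\ell)\in\CE .
\end{equation}

It remains to express \eqref{A3} through $\rho$. Let $\beta(c)\in\CN$ add $cv_1'$ to $v_2$ and $c^*v_2+\frac12c^*cv_1'$ to $v_3'$. It commutes with $\bar U$. For $u\in U$ we have
$$u\beta(c)=n(u_{12}c)\beta(c)u .$$
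Moreover $\beta(c)\CL_y=\bar u_0\CL_y$ for an element $\bar u_0\in\bar U$ with $(\bar u_0)_{21}=-y^{-1}c$. Take $c=(z^\iota)^{-1}$. Then $\chi_z(n(u_{12}c))=\xi(u)$ and $\tr(y^{-1}c)=\tr(z^{-1}\bar y)$. Two changes of variables now give
$$\hat\CA_s(z,y)=\psi_E(\tr z^{-1}\bar y)\int_{\bar U/[\bar U,\bar U]}\rho\big(\ell(\bar u\beta(c)\,\cdot)\big)(y)\,\bar\xi(\bar u)^{-1}d\bar u .$$
The function $\ell$ is invariant under a lattice in $\Hom(V_2',V_1)$, and commutators pair this space nondegenerately with $\bar U/[\bar U,\bar U]$. So the last integral is a finite sum, and \eqref{rho} applies to each term.
\end{proof}

\subsection{An uncertainty principle}
\begin{lem}\label{unc}
Let $k$ be a $p$-adic field with residue field of odd order $q\ge7$, and fix an unramified additive character. Let $\phi\in\CS(M_2(k))$ be supported on $v(\det)\ge a$, with $\hat\phi$ supported on $v(\det)\ge b$.
\begin{enumerate}
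\item If $a+b>0$, then $\phi=0$.
\item If $a+b=0$, then $\phi$ is invariant under scaling by units. If $a=b=0$, then $\hat\phi=\phi$.
\item Let $a+b=0$ and $v(\det c)<a$. Suppose that $v(\pair{z,c})\ge a$ whenever $\phi(z)\ne0$ and $v(\det z)=a$. Then $\phi=0$.
\end{enumerate}
\end{lem}
\begin{proof}
In the Weil representation, $\phi$ is fixed by an upper and a lower unipotent lattice. These generate $\SL_2(k)$ if $a+b>0$, and a maximal compact subgroup if $a+b=0$. This gives (1) and (2).

For (3), use the form $Q=\varpi^{-a}\det$ and its Fourier transform. Then $\phi$ is fixed by $\SL_2(\CO)$, and $|Q(c)|>1$. Suppose that $\|\phi\|_2=1$. The mass of $|\phi|^2$ on $|Q|<1$ is the average of $\pair{n(u)\phi,\phi}$ over $u\in\varpi^{-1}\CO$. The Weil representation is tempered, so this is at most
$$\frac1q+\Xi(\diag(\varpi,\varpi^{-1}))=\frac1q+\frac{3q-1}{q(q+1)}<\frac4q ,$$
where $\Xi$ is the Harish-Chandra function. The mass on $\pair{z,c}_Q\in\CO$ is the squared norm of the average of $\hat\phi$ over translations by $\CO c$. For every $x$, the set of $u\in\CO$ with $Q(x+uc)\in\CO$ has volume at most $2/q$. By Cauchy--Schwarz this mass is at most $2/q$. The two sets cover the support of $\phi$, so $1<6/q$, a contradiction.
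\end{proof}

Now let $\Phi$ and $f$ both be supported where $\det g$ generates a fixed ideal $\mathfrak d$. From here on $\CA_s$ denotes the \emph{difference} of the two series.

\begin{prop}\label{unique}
Suppose that $\CA_s\ne0$, and let $j$ be minimal with $\CA_j\neq0$.
\begin{enumerate}
\item $I_x(\Phi)\ne J_x(f)$ for some $x$ with $v_E(\N x_1)=j$.
\item $j\le0$.
\item Let $E$ be a field and $j=0$. Then $\CA_0(\cdot,y)$ equals its Fourier transform. Where $\N p$ is a unit, it equals $I_x(\Phi)-J_x(f)$ and is supported on $\pair{p,\bar y}\in\CO_E$.
\end{enumerate}
\end{prop}
\begin{proof}
The term $\ell_\Fa$ contributes to $\CA_j(p,y)$ only if $\Fj=\Fa(\N p)^{-1}$ satisfies $v_E(\Fj)=j$ and $\Fj/\bar\Fj=\mathfrak d\,(\N y)$. These conditions determine $\Fj$ in terms of $j$ and $y$. Thus $\CA_j(\cdot,y)$ is supported on $\N p\in\Fj^{-1}$. Where $(\N p)=\Fj^{-1}$, it equals $|\N p|^{-3}(I_x(\Phi)-J_x(f))$.

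By Proposition \ref{FE} and Lemma \ref{order}, $\hat\CA_j$ is supported on $v_E(\N z)\ge j$. Hence it is supported on $\N z\in\Fj$. This is clear if $E$ is a field. In the split case, fix a component of $z$ at which the condition fails, and apply Lemma \ref{unc}(1) in the other component.

So the case $a+b=0$ of Lemma \ref{unc} holds at each prime of $E$. By Lemma \ref{unc}(1), if $\CA_j(\cdot,y)\ne0$, then it is nonzero somewhere on $(\N p)=\Fj^{-1}$, and its transform is nonzero somewhere on $(\N z)=\Fj$. This proves (1).

By Lemma \ref{unc}(2), $\CA_j$ is invariant under scaling $p$ by $\CO_E^\times$. It is also invariant under $(p,y)\mapsto(-p,-y)$, so it is even in $y$. On $(\N z)=\Fj$ we have $\hat\CA_j(z,y)=\psi_E(\tr z^{-1}\bar y)\mu_0(y)$, and $\mu_0$ is even by Lemma \ref{order}. So $\psi_E(2\tr z^{-1}\bar y)=1$ on this part of the support. Scaling $z$ by units gives $\pair{z,\bar y}\in\Fj$ there. This proves (3).

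Finally $v_E(\N\bar y)=0$. If $j>0$, then $\N\bar y$ has smaller valuation than $\Fj$ at some prime of $E$. Lemma \ref{unc}(3) with $c=\bar y$ then gives $\CA_j=0$. This proves (2).
\end{proof}

Consequently, \emph{if $I_x(\Phi)=J_x(f)$ whenever $v_E(\N x_1)\le0$, then $R(\ell_\Fa)\Phi$ matches $R(\ell_\Fa)f$ for all $\Fa$.} By induction, $R(a)\Phi$ matches $R(a)f$ for all $a\in\CH_1$.

\subsection{The end of the proof}
Consider $\Phi_0$ and $1_K$. If $\Phi_0(m(x)u)\ne0$, then the Gram matrix of $m(x)u$ for $\mathsf S$ is integral and unimodular. So $\N x_1$ is integral, and if it is a unit, then $u\in U(\CO)$. The same two statements hold for $u$ and $\bar u$ when $\bar uxu\in K$. Hence, for $v_E(\N x_1)\le0$, both orbital integrals equal $1_{M(\CO)}(x)$.

This proves the theorem for the subalgebra of $\CH$ generated by $\CH_1$ and the center; here we use the action of $\CO_D^\times$ to pass from $\lambda=1$ to $\lambda\in\CO^\times$. In the split case this subalgebra is all of $\CH$.

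Let $E$ be a field, and put $\bd=\bd(\varpi)$ and $\Lambda_0=\CO_E^6$. One more generator of $\CH$ is needed. We must match $f=1_{K\bd K}$ with
$$\Phi(g)=\sum_{\Lambda\supset g\Lambda_0}\phi_\Lambda\qquad(v(\lambda(g))=1).$$
Here $\Lambda$ runs over the self-dual lattices defined over $F$, and $\phi_\Lambda=\omega(g')\phi_0$ if $\Lambda=g'\Lambda_0$ with $g'\in\Sp$. We normalize $e=1$, so that $v(\N d)=-1$. Once $\Phi$ and $f$ match, so do their translates by $\CH_1$ and the center. In rank one, the sum over the $q+1$ self-dual lattices containing $\pair{\varpi e_3,e_4}$ is
\begin{equation}\label{rank1}
1_{\CO_D}(d)+q^{-1}1_{\{\varpi d\in\CO_D,\ \varpi\N d\in\CO\}}(d).
\end{equation}

\textbf{Step 1: the leading term.} As before, both integrals vanish unless $\N x_1$ is integral. If it is a unit, only integral $u$ and $\bar u$ contribute. By \eqref{rank1}, both integrals then equal $1$ if $x$ is integral, and $0$ otherwise.

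\textbf{Step 2: reduction to one kind of point.} Translate $\Phi$ and $f$ on the left by $\bd$ and apply Proposition \ref{unique}. By Step 1 we have $j\ge0$, so it suffices to prove that $\CA_0=0$. We keep the coordinates $(p,d)$ of the untranslated $x$. In them, Proposition \ref{unique}(3) refers to the form $\varpi\N$.

Both contributions to $\CA_0$ are supported on $\varpi p\in\CO_{D_E}$. For $\Phi$ this follows from \eqref{A1}, since the terms with $|A|\ge1$ involve only lattices $\Lambda$ containing $\varpi e_1$. For $f$, the relevant operator is $\ell_{\varpi^n}$ with $n=v(\N p)+1$, and it is supported on $\varpi^{-n}M_6(\CO_E)$.

So $\CA_0(\cdot,d)$ is a function of the reduction $p_0\in M_2(\BF_{q^2})$ of $\varpi p$. It is supported on $\N p_0=0$ and is invariant under the finite Fourier transform. If it is nonzero at $p_0\neq0$, then $\varpi\pair{p,d}$ is integral for every lift $p$ with $v(\N p)=-1$. This forces $\varpi d$ to be integral, with reduction $d_0\ne0$, and $\pair{p_0,d_0}=0$. A Fourier invariant function supported on a line in $M_2(\BF_{q^2})$ is zero. It therefore suffices to show that $I_x(\Phi)=J_x(f)$ when
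$$\N p_0=\N d_0=\pair{p_0,d_0}=0,\qquad p_0\notin\BF_{q^2}d_0 .$$
By the choice of lifts and the action of $\CO_D^\times$, we may assume that $\N p=\N d=\varpi^{-1}$. Then $m(x)=\bd$. The matrices $p_0$ and $d_0$ have the same kernel or the same image, but not both.

\textbf{Step 3: the value of $J_x$.} We have $x\in M(\CO)\bd M(\CO)$. For $x=\bd$, matrix multiplication shows that if $\bar uxu$ is integral, then $u$ or $\bar u$ is integral. There are $q^3$ classes $u$ with $xu$ integral. For these, $\varpi u_{12}$ runs modulo $\varpi$ over the matrices with image in $\ker x_1$ which kill $\ker x_2$. So their character sum is $q^3$ if the reductions of $x_1$ and $x_2$ have the same kernel, and $0$ otherwise. The same holds for $\bar u$, with images in place of kernels. Hence $J_x(f)=q^3-1$.

\textbf{Step 4: the value of $I_x$.} We have
$$I_x(\Phi)=q^3\sum_{u\in U/U(\CO)}\psi_0(u)^{-1}\Phi(\bd u)(p,d).$$
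Integrality of the Gram matrix of $\bd u$ forces $\varpi(u_{12},u_{13})$ to be integral, of rank at most one modulo $\varpi$. It then shows that each contributing $u\ne1$ has the form $k\,u(b,a)k^{-1}$. Here $k=(k_1,k_2)\in\SL_2(\CO_E)\times\SL_2(\CO)$ is taken modulo the Iwahori subgroup, $(b,a)\in\BF_{q^2}\times\BF_q$ is nonzero, $k_2=1$ if $b=0$, and $u(b,a)$ sends
$$e_4\mapsto e_4+\varpi^{-1}be_1,\qquad e_6\mapsto e_6+\varpi^{-1}(\bar be_3+ae_1).$$
The character $\psi_0$ is trivial unless both $k_i$ are nontrivial, and then it is a nontrivial character of $b$. At our point, a nontrivial $k_i$ acts by the Fourier transform in the corresponding variable for the form $\varpi\N$. This transform takes $\phi_0$ to the value $q^{-4}$ in $p$, and $q^{-2}$ in $d$.

The sum of $\bd u(b,a)\Lambda_0$ and its conjugate has colength one in $\Lambda_0$. So $\Phi(\bd u(b,a))$ is obtained from \eqref{rank1} by an element of the integral Siegel parabolic subgroup. For $b=0$ it is $1_{\CO_{D_E}}$ times \eqref{rank1}. For $b\ne0$ put $a'=a/b\bar b$. Then it is $\phi_0+q^{-1}\phi'$, where
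$$\phi'(p,d)=\psi(\pair{\delta,d}+a'\N\delta)$$
if there is $\delta\in\varpi^{-1}\CO_D$ with $\varpi\N\delta\in\CO$, $bp\equiv\delta$ and $d\equiv-a'\delta$ modulo integral elements, and $\phi'(p,d)=0$ otherwise. The contributions to the sum are as follows.
\begin{itemize}
\item $u=1$. The lattices $\Lambda$ correspond to the Lagrangians of $\BF_q^6$. The $q^6$ that are transversal to $\pair{e_1,e_3,e_5}$ give $q^{-6}$ each. The $q^3$ that meet it exactly in the kernel of $(p_0,d_0)$, which is a line, give $q^{-4}$ each. The others give $0$. The total is $1+q^{-1}$.
\item $b=0$. Only $k_1\ne1$ contributes, and gives $(q-1)q^2\cdot q^{-4}\cdot q^{-1}$.
\item $b\ne0$, $k_2=1$. For $k_1=1$ we get $0$, since $p_0\notin\BF_{q^2}d_0$. For $k_1\ne1$ we have $\delta=-d/a'$, and the sum of the phases over $a'\neq0$ is $-1$. The total is $-(q^2-1)q^2\cdot q^{-4}\cdot q^{-1}$.
\item $b\neq0$, $k_2\ne1$. The transform in $d$ kills the terms with $\delta\not\equiv0$. So only $k_1\ne1$ contributes, and the total is $-q\cdot q^3\cdot q^{-6}(1+q^{-1})$.
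\end{itemize}
The four terms add up to $1-q^{-3}$. Hence $I_x(\Phi)=q^3-1$, and Theorem \ref{FL} is proved. \qed

\section{The proof of the spectral identity}\label{sec:spec}
\subsection{The geometric side}
For $\Phi=\Phi_{f,\phi}$ and $f'$ put
\begin{align*}
\Theta_\Phi(g)&=\int_{F^\times\backslash\BA^\times}\sum_{\gamma\in\Sp(F)\backslash G(F)}\theta(1,\Phi(\gamma zg))\,dz,\\
K_{f'}(g,g')&=\int_{F^\times\backslash\BA^\times}\sum_{\gamma\in G_D(F)}f'(g^{-1}\gamma zg')\,dz .
\end{align*}
Unfolding gives
\begin{equation}\label{unfold}
\int_{[G]}\Theta_{h\Phi}\,\varphi=\theta(R(f)\varphi,\phi)(h).
\end{equation}

Suppose that $\Phi$ is regular at some place. Then only the $\gamma\in G^{reg}(F)$ contribute to $W(\Theta_\Phi)$. Write them as $mu$, with $m$ taken modulo $\SL_2(E)\times\SL_2(F)$. The sum over $u$ unfolds the integral over $U$. The integral over the quotient of $N_0\cap M$ selects the terms $(p,d)$ of the theta series for which $m$ is the class of $m(x)$. So, before integration over $z$, the Whittaker coefficient is $\sum_{x\in M_D(F)}I_x(\Phi)$. In the same way, the $(\bar\xi,\xi)$-coefficient of $K_{f'}$ comes from $\sum_xJ_x(f')$.

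Under the hypotheses of Theorem \ref{spectral}, Theorem \ref{FL} therefore gives, for all $a\in\CH^S$ and all $h$,
\begin{equation}\label{geom}
W(R(a)\Theta_{h\Phi})=\iint K_{R(a)f'}(\bar uh_1,uh_2)\,\bar\xi(\bar u)\xi(u)^{-1}d\bar u\,du .
\end{equation}

\subsection{Square integrability}
The function $\Theta_\Phi$ need not be square integrable. One Hecke operator repairs this.

\begin{lem}\label{L2}
Let $v\notin S$ be split in $E$, with $f_v=1_K$. There is $a_v\in\CH_v$, with $c(a_v)\neq0$, such that $R(a_v)\Theta_\Phi$ is a smooth vector of $L^2([G])$.
\end{lem}
\begin{proof}
Let $\alpha_1,\dots,\alpha_6$ be the Satake variables of $\GL_6$, and put $\beta_i=\alpha_i/\alpha_{7-i}$. Take $a_v$ with Satake transform
$$\prod_{\sigma\in S_6}\prod_{i=1}^3\big(1-q^{-i}\sigma(\beta_1\cdots\beta_i)\big).$$
Since $\pi_v$ is generic and unitary, $q^{-1/2}<|\alpha_i|<q^{1/2}$. So $c(a_v)\ne0$.

By \eqref{unfold}, it suffices to bound the integral of $\theta\cdot R(a_v)\varphi$ over $\Sp(F)\backslash\Sp(\BA)$ by a constant times $\|\varphi_1\|_2$. Here $\varphi=R(f)\varphi_1$ and $\varphi_1\in C_c^\infty([G])$. Note that $\varphi$ has uniform moderate growth, with constants $O(\|\varphi_1\|_2)$.

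Choose a rational flag in our Lagrangian. For $i=1,2,3$ let $P_i$ be the stabilizer of its $i$-dimensional member, and let $\lambda_i$ be the corresponding central cocharacter. Let $c_i\varphi$ be the constant term of $\varphi$ along $P_i\subset G$. Let $c_i\theta$ be the part of the theta series indexed by the linear maps to $D$ which vanish on the $i$-dimensional member. It is left invariant under $P_i(F)\cap\Sp$ and under the adelic unipotent radical, and $\lambda_i(a)$ multiplies it by $|a|^{2i}$. On a Siegel set, applying $1-c_i$ to $\varphi$ or to $\theta$ produces rapid decay in the $i$-th simple root, also simultaneously for several $i$. For $\varphi$ this is \cite[I.2.10--11]{MW}.

Use the Langlands partition of $\Sp(F)\backslash\Sp(\BA)$. The piece attached to $I\subset\{1,2,3\}$ is cut out by a compact condition on the Levi subgroup of $\cap_{i\in I}P_i$ modulo its center, and by lower bounds on the simple roots $i\in I$. On this piece, expand both factors using $1=c_i+(1-c_i)$ for $i\in I$. In each term, an index $i$ either gives rapid decay, or has $c_i$ applied to both factors.

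For indices of the second kind, $a_v$ acts on the constant term through its Satake transform for the corresponding Levi subgroup. This is divisible by the product of the $1-q^{-i}\tau_i$, where $\tau_i$ is normalized left translation by $\lambda_i(\varpi_v)$. On $\lambda_i(a)$, the square root of the modular character for $G$ is $|a|^{i(6-i)}$, and the modular character for $\Sp$ is $|a|^{i(7-i)}$. Since $i(6-i)+2i-i(7-i)=i$, applying $q^{-i}\tau_i$ has the same effect on the integral as shifting the lower bound on the $i$-th root. So $1-q^{-i}\tau_i$ confines that root to a bounded interval. Every term is thus $O(\|\varphi_1\|_2)$. The same argument applies to derivatives.
\end{proof}

\subsection{The end of the proof}
Fix $h$, and choose $v$ as in Lemma \ref{L2} with $h_v$ a unit. Replace $a$ by $aa_v$ in \eqref{geom}. By the Dixmier--Malliavin theorem and the compactness of unipotent quotients, each side is then a finite sum of $L^2$-matrix coefficients of $a$. Each side is therefore the integral of the Satake transform of $a$ against a complex measure on the compact space of unitary spherical parameters outside $S$.

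By the Stone--Weierstrass theorem the two measures are equal. Their masses at $c$ are obtained by projecting to $L^2_c$. By \eqref{unfold}, these masses are $c(a_v)$ times the two sides of Theorem \ref{spectral}. \qed

\appendix
\section{The proof of Proposition \ref{nonzero}}\label{sec:app}
\subsection{Conormal vectors}
Let $k$ be the local field. Over $\bar k$ our groups are $\GL_6\times\GL_1$, and we identify $\Fg$ with its dual by the trace form. Let $Z$ be an irreducible component of the Zariski closure of the support of $T$. We work near general points of $Z$ which lie in the support.

For archimedean $k$, suppose that $T$ is locally supported on a submanifold, with top transversal symbol $\sigma$. Each central element of the enveloping algebra satisfies a monic polynomial equation on $T$. So, if it has positive transversal order, \emph{its transversal symbol is nilpotent on $\sigma$}.

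For $p$-adic $k$, let $K_r$ be the congruence subgroups, let $\gamma$ be a cocharacter with grading $\Fg=\oplus\Fg_i$, and fix a large integer $n$. Put
$$J_r=\gamma(\varpi)^{-r}K_{r-n}\gamma(\varpi)^r .$$
Let $\chi_{r,X}$ be the character of $J_r$ obtained by conjugation from $\exp Y\mapsto\psi(\varpi^{-r}\tr XY)$. We use two facts.
\begin{itemize}
\item If $T$ is nonzero on a translate of $\chi_{r,X}^{-1}1_{J_r}$ for infinitely many $r$, and $X$ lies in a fixed compact set, then the invariant polynomials of $X$ are $O(|\varpi|^n)$. This is Howe's theorem on characters of congruence subgroups \cite{HC}.
\item For any distribution and any decreasing basis of compact open subgroups, every point of the support is a limit of points whose small cosets all have nonzero mass. To find such points, choose nested cosets.
\end{itemize}

\emph{The conormal vectors $X$ of $Z$ are nilpotent.} In the archimedean case the invariant polynomials of $X$ are transversal symbols. In the $p$-adic case take $\gamma=1$, and note that $\chi_{r,X}$ is trivial on the part of $Z$ in a small coset of $J_r$.

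\subsection{The proof of (1)}
Write the generic character as $\psi(\tr fY)$ with $f\in\Fg_{-1}$ for the principal grading. The component $Z$ is right $N_0$-stable, so its conormal vectors lie in the Borel subalgebra. They are nilpotent, so $Z$ is stable under the Borel subgroup. We claim that $\tr Xf=0$ for every conormal vector $X$.

In the archimedean case, modulo equivariance, the Casimir element is a torus operator plus a nonzero multiple of $f$. Its transversal symbol is a multiple of $\tr Xf$, which proves the claim.

In the $p$-adic case take $\gamma$ principal. Then $\Fg_i$ has level $r(1-i)-n$ in $J_r$. By equivariance and the second fact, there are points $g$ near a given one such that $T$ is nonzero on the $g$-translate of $\chi_{r,f}^{-1}1_{J_r}$ for all large $r$. Let $X$ be conormal at $g$, with degree one part $X_1$. If $\bar u\in J_r$ is lower unipotent and $g\bar u\in Z$, then $\tr(X_1\log\bar u)=O(\varpi^{3r-n})$. Hence $\chi_{r,X_1}$ is trivial on $J_r\cap g^{-1}Z$, and we may replace $f$ by $f+X_1$. Thus $\tr(f+X_1)^2=2\tr Xf$ is $O(|\varpi|^n)$, and the claim follows as $n\to\infty$.

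The Borel subalgebra and $f$ generate $\Fg$. So $Z=G$, and (1) follows.

\subsection{The proof of (2)}
After translation by $w'$, the distribution is equivariant on both sides under $H=D^\times U_D$. To a point $g$ attach the two parabolic subgroups $P=P_D$ and $P'=gPg^{-1}$, with nilradicals $\Fu$ and $\Fu'$. They stabilize flags of type $(2,2,2)$. The two characters are given by elements $f,f'$ which identify consecutive graded pieces of the respective flags. A torus in $P\cap P'$ splits both flags, giving a decomposition $\oplus V_{ij}$ and a common Levi subgroup $L$. Suppose that the general point of $Z$ lies in a Bruhat cell $C$ which is not open.

The conormal vectors of $Z$ are nilpotent elements of $\Fp\cap\Fp'$. So the centers of both Levi factors, and that of $L$, are tangent to $Z$. On $Z$ the two characters agree on $\Fu\cap\Fu'$, by the usual unipotent stabilizer argument \cite{JSZ}. Using the centers of the Levi factors, we see that each block of each character vanishes on $\Fu\cap\Fu'$. This says that $f$ preserves the filtrations induced by the second flag on the graded pieces of the first, and conversely. Let $C_1\subset C$ be the locus where this holds.

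For $i=1,2,3$, list the two indices $j$ which occur in the $i$-th graded piece. These pairs must decrease weakly with $i$. Apart from the open cell, this leaves
$$(33,12,12),\qquad(23,23,11),\qquad(23,13,12).$$
In these cases the conormal space $\Fu\cap\Fu'$ of $C$ is spanned by one, one and two rank one maps $X$ respectively. Each of them lowers both $i$ and $j$ by one. The locus $C_1$ is defined by the functions $\tr Xf$ and $\tr Xf'$. On it, $Xf$ and $fX$ lie in $\Fu'$. Put
$$\kappa(X)=\tr\big(f'(Xf+fX)\big).$$

In the third case exactly one of the two terms is nonzero, for each of the two maps $X$. In the first two cases both terms are nonzero, and the center of $L$ scales them by different characters. In every case, $\kappa$ cannot vanish identically along $Z$. We reach a contradiction by showing that it does.

\emph{The archimedean case.} Write the cubic Casimir element in Poincar\'e--Birkhoff--Witt form for $P$, and use left equivariance. Each remaining term has at most one factor from $\bar\Fu$. So its transversal order along $C$ is one. Up to a nonzero constant, its transversal symbol at $X$ is the derivative along $Xf+fX$, plus a multiple of $\tr Xf$.

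At any point of $C$, the element $Xf+fX$ is the sum of an element of $\Fu'$ and $\tr Xf$ times an element of $\Fp\cap\Fp'$. By right equivariance the first part acts by a function, which on $C_1$ is a nonzero multiple of $\kappa(X)$. The derivative along the second element preserves the ideal $\mathcal I$ generated by the functions $\tr Xf$.

A power of $\mathcal I$ kills $\sigma$. On the graded pieces of the filtration by the kernels of the powers of $\mathcal I$, the symbol acts as multiplication by $\kappa$. It is nilpotent on $\sigma$, so $\kappa$ vanishes on the support of $\sigma$.

\emph{The $p$-adic case.} Let $\gamma$ have weight $-(i+j)$ on $V_{ij}$. Every root of positive degree lies in $\Fu+\Fu'$. On $C_1$ the two characters are trivial in degrees at least $2$. In degree one they are both given by a single $Y\in\Fg_{-1}$.

The second flag singles out a line in some of the graded pieces of the first, and on $C_1$ these lines correspond under $f$. Let $\bar N\subset D^\times$ be a one-parameter unipotent subgroup which moves this line, and define $\bar N'$ in the same way for $P'$. Near the base point, $C_1$ is the product of $L$ with an orbit of the unipotent group $U\bar N\times\bar N'U'$. So $T$ is determined there by a distribution $T_L$ on $L$.

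Let $l\in L$ be close to $1$, and let $Y$ be attached to $l$. By the Iwahori factorization, $C_1\cap J_rl$ is the orbit of $(L\cap J_r)l$ under the elements of these unipotent groups which lie in $J_r$. Hence the value of $T$ on the $l$-translate of $\chi_{r,Y}^{-1}1_{J_r}$ is a nonzero multiple of the $T_L$-mass of $(L\cap J_r)l$. For a dense set of points $l$ in the support, this is nonzero for all large $r$.

For $X\in\Fu\cap\Fu'$, the character $\chi_{r,X}$ is trivial on $J_r\cap PP'=(J_r\cap P)(J_r\cap P')$. So we may replace $Y$ by $Y+X$. Thus $\tr(Y+X)^3=3\kappa(X)$ is $O(|\varpi|^n)$. Letting $n\to\infty$ gives $\kappa=0$ on the support. This completes the proof. \qed

\end{document}
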